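\documentclass[11pt]{smfart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[french,english]{babel}

\renewcommand{\P}{{\mathbf P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Denominators of the Chern character]{Denominators of the Chern character in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Haution's integrality conjecture for the homological Chern character of an arbitrary variety over an arbitrary field. The open case was that of the prime $p$ equal to the characteristic. Over a perfect field we obtain much smaller denominators at $p$ for cycles of small dimension. It follows that the analogue of the Griffiths--Harris conjecture on degrees of curves fails in characteristic $p$ from dimension $2p-1$ on.
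\end{abstract}

\begin{altabstract}
Nous d\'emontrons la conjecture d'int\'egralit\'e de Haution pour le caract\`ere de Chern homologique, sans restriction sur la caract\'eristique. Sur un corps parfait, nous obtenons des bornes plus fortes, que nous appliquons aux degr\'es des sous-vari\'et\'es d'une hypersurface.
\end{altabstract}

\maketitle

\section*{Introduction}

Let $p$ be a prime number and $X$ a separated scheme of finite type over a field $k$. We write $G(X)$ for the Grothendieck group of coherent sheaves on $X$ tensored with $\Z_{(p)}$, and $G_n(X)$ for the submodule generated by the sheaves whose support has dimension at most $n$. Let
$$\tau_r : G(X) \to CH_r(X)\otimes\Q$$
be the component of dimension $r$ of the homological Chern character, that is, of the Riemann--Roch transformation of Baum, Fulton and MacPherson. Let $A_r(X)$ be the image of $CH_r(X)\otimes \Z_{(p)}$ in $CH_r(X)\otimes \Q$. Haution proved the following result.

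\begin{theo}[\cite{haution}]\label{known}
Let $0\le r\le n$. Suppose either that the characteristic of $k$ is not $p$, or that $n-r<p(p-1)$. Then
$$p^{\lfloor (n-r)/(p-1)\rfloor}\,\tau_r(G_n(X))\subset A_r(X). \qquad \Box$$
\end{theo}

The integrality conjecture of \cite{haution} asserts that neither hypothesis is needed. Its topological model is a theorem of Adams \cite{adams}. For the structure sheaf of a smooth variety, it only expresses the value of the denominators of the Todd polynomials. The general case would thus follow from resolution of singularities. When $p$ is invertible in $k$, Gabber's alterations of degree prime to $p$ can be used instead. In characteristic $p$ there is no such substitute, and to our knowledge the conjecture has remained open for $n-r\geq p(p-1)$. Haution's main application was the construction of Steenrod operations modulo torsion. Steenrod operations in characteristic $p$ have since been obtained through motivic homotopy theory, by Primozic \cite{primozic} and by Annala and Elmanto \cite{AE}.

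We prove the conjecture in full (Theorem \ref{integrality}). Over a perfect field of characteristic $p$, the method gives more than resolution of singularities would suggest. For fixed $r$, the exponent of $p$ in the denominator grows like $\log n$, and not like $n$. Precisely (Theorem \ref{small}),
$$p^{ar}\,\tau_r(G_n(X))\subset A_r(X)\qquad\text{whenever } n<p^a(r+1).$$

This bound produces cycles, even on smooth varieties. Griffiths and Harris \cite{GH} conjectured that every curve on a very general complex hypersurface of degree $d\geq 6$ in $\P^4$ has degree divisible by $d$. Koll\'ar \cite{kollar} obtained the first divisibility results. Paulsen \cite{paulsen} proved the conjecture, and its analogue in higher dimension, for infinitely many $d$. In contrast, over a perfect field of characteristic $p$, every hypersurface of dimension at least $2p-1$ whose degree $d$ is a multiple of $p$ contains a curve of degree not divisible by $d$. Theorem \ref{hyp} gives a more precise statement, for subvarieties of any dimension.

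The proof combines two facts. The first is well known: the direct image $F_*$ under the Frobenius morphism multiplies $\tau_r$ by $p^r$. It is the basis of Roberts's use of the Riemann--Roch theorem in local algebra \cite{roberts}. The second is a divisibility property of $F_*$ (Theorem \ref{frob}), whose simplest form is
$$F_*G_n(X)\subset G_{\lfloor n/p\rfloor}(X)+p\,G(X).$$
We obtain it by induction on the dimension, removing one inseparable extension of degree $p$ at a time. At each step an Adams operation pushes the error term into codimension $p-1$, a device which goes back to Adams. We have no control over the singularities of the subvarieties which appear, so the induction has to be carried out for all varieties at once.

All schemes below are separated and of finite type over a field. Of the transformation $\tau$ we use its construction and the properties given in \cite[\S\S 18.2, 18.3]{fulton}. In particular, $\tau$ commutes with proper direct images, $\tau_r$ vanishes on $G_{r-1}(X)$, and $\tau_r[\cO_V]=[V]$ if $V\subset X$ is integral of dimension $r$. If $X$ is integral of dimension $n$, the generic rank identifies $G(X)/G_{n-1}(X)$ with $\Z_{(p)}$. By Chow's lemma and induction on $n$, the module $G_n(X)$ is generated by the classes $f_*[\cO_W]$, where $f:W\to X$ is proper and $W$ is integral, quasi-projective, of dimension at most $n$. We put $G_n=0$ for $n<0$, and we write $v$ for the $p$-adic valuation.

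\section{Direct images of coherent sheaves under an inseparable morphism}

In this section $k$ is a perfect field of characteristic $p$, and all $k$-schemes are quasi-projective. We need the homological Adams operations.

\begin{theo}[{\cite[Th\'eor\`eme 7]{soule}}]\label{adamsop}
Let $u$ be a positive integer prime to $p$. There are endomorphisms $\psi$ of the modules $G(X)$ which commute with projective direct images, and such that $\psi[\cO_X]$ has generic rank $u^{-n}$ whenever $X$ is integral of dimension $n$. $\Box$
\end{theo}

\begin{lem}\label{projector}
For each $n\geq 0$, there are endomorphisms $\Pi_n$ of the modules $G(X)$ which commute with projective direct images and satisfy
$$(\Pi_n-1)\,G_n(X)\subset G_{n-1}(X),\qquad \Pi_n\,G_{n-1}(X)\subset G_{n-p+1}(X).$$
\end{lem}

\begin{proof}
Take for $u$ a primitive root modulo $p$. Applying Theorem \ref{adamsop} to the integral closed subschemes of $X$, we see that $\psi$ preserves $G_j(X)$ and acts on $G_j(X)/G_{j-1}(X)$ by $u^{-j}$. Put
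$$\Pi_n=\prod_{i=1}^{p-2}\frac{u^n\psi-u^i}{1-u^i},$$
the product being empty if $p=2$. The denominators are units of $\Z_{(p)}$. Each factor induces the identity on $G_n/G_{n-1}$, and the factor of index $i$ maps $G_{n-i}$ into $G_{n-i-1}$.
\end{proof}

Let $\varphi:W\to Y$ be a $k$-morphism. We say that $\varphi$ has \emph{rank at most $s$} if, for every scheme point $w\in W$, with image $y\in Y$, the residue fields satisfy
$$[\kappa(w)^p\,\kappa(y):\kappa(w)^p]\le p^s.$$
This degree can only decrease when $\kappa(w)$ is replaced by a larger field. The property is therefore inherited by the composite of $\varphi$ with any morphism $W'\to W$.

For $0\leq j\le n$ and $s\geq 0$, put
$$c(j,n,s)=\max\Bigl(0,\; j-s-\Bigl\lfloor \frac{n-j}{p-1}\Bigr\rfloor\Bigr).$$

\begin{prop}\label{key}
Let $\varphi:W\to Y$ be a projective morphism of rank at most $s$. For every $n\geq 0$,
$$\varphi_*G_n(W)\subset \sum_{j=0}^n p^{c(j,n,s)}\,G_j(Y).$$
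\end{prop}

\begin{proof}
Denote the right-hand side by $M(n,s)$, and put $M(n,s)=0$ for $n<0$. The definition of $c$ shows that
\begin{equation}\label{inclusions}
M(n-1,s)+p\,M(n,s+1)+M(n-p+1,s+1)\subset M(n,s).
\end{equation}
We argue for all $\varphi$ at once, by induction on $n$ and, for fixed $n$, by descending induction on $s$. If $s\geq n$, then $M(n,s)=G_n(Y)$ and there is nothing to prove. Suppose $s<n$. It is enough to show that $\varphi_*[\cO_W]\in M(n,s)$ when $W$ is integral of dimension $n$.

We first factor $\varphi$. Let $E=k(W)$, and let $y\in Y$ be the image of the generic point of $W$. As $k$ is perfect, $[E:E^p]=p^n>p^s$. There is thus a field $E_1$ with
$$E^p\,\kappa(y)\subset E_1\subset E,\qquad [E:E_1]=p.$$
The sheaf $\cO_W\cap E_1$ is a coherent $\cO_W^p$-algebra. It defines, on the topological space of $W$, an integral $k$-scheme $W_0$ with function field $E_1$. This scheme is finite over the Frobenius twist of $W$, hence quasi-projective. The morphism $\varphi$ factors as $W\to W_0\to Y$. The first arrow is finite and surjective, so the second one is proper, hence projective.

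By the flattening theorem \cite[I, 5.2.2]{RG}, there is a projective birational morphism $W_1\to W_0$, with $W_1$ integral, such that the strict transform $W'$ of $W$ is flat over $W_1$. The scheme $W'$ is integral, and we have morphisms
$$b:W'\to W,\qquad g:W'\to W_1,\qquad \varphi_1:W_1\to Y$$
with $\varphi\circ b=\varphi_1\circ g$. Here $b$ is projective and birational, $g$ is finite and flat of degree $p$, and $\varphi_1$ is projective.

We claim that $\varphi_1$ has rank at most $s+1$. Let $w_1\in W_1$, and let $w'\in W'$ lie over $w_1$. Put $L'=\kappa(w')$, $L=\kappa(w_1)$ and $C=\kappa(\varphi_1(w_1))$. The fibres of $g$ have degree $p$, so $[L':L]\le p$. Since $\varphi\circ b$ has rank at most $s$, we get
$$[L^pC:L^p]\le [L'^pC:L'^p]\,[L'^p:L^p]\le p^{s+1},$$
as claimed.

The class $b_*\Pi_n[\cO_{W'}]$ has generic rank $1$, and $g_*[\cO_{W'}]$ has generic rank $p$. We may therefore write
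$$[\cO_W]=b_*\Pi_n[\cO_{W'}]+z,\qquad g_*[\cO_{W'}]=p\,[\cO_{W_1}]+z_1,$$
with $z\in G_{n-1}(W)$ and $z_1\in G_{n-1}(W_1)$. As $\Pi_n$ commutes with $g_*$, this gives
$$\varphi_*[\cO_W]=\varphi_*z+p\,\varphi_{1*}\Pi_n[\cO_{W_1}]+\varphi_{1*}\Pi_nz_1.$$
By Lemma \ref{projector}, $\Pi_nz_1$ lies in $G_{n-p+1}(W_1)$. By the induction hypotheses, the three terms lie respectively in $M(n-1,s)$, in $p\,M(n,s+1)$ and in $M(n-p+1,s+1)$. We conclude by \eqref{inclusions}.
\end{proof}

Let $F:X\to X$ be the absolute Frobenius morphism, which is finite. Put
$$c(j,n)=c(j,n,0)=\max\Bigl(0,\Bigl\lceil\frac{pj-n}{p-1}\Bigr\rceil\Bigr).$$

\begin{theo}\label{frob}
Let $X$ be a quasi-projective scheme over a perfect field of characteristic $p$. For every $n\geq 0$,
$$F_*G_n(X)\subset\sum_{j=0}^n p^{c(j,n)}\,G_j(X).$$
In particular, $F_*G_n(X)\subset G_{\lfloor n/p\rfloor}(X)+p\,G(X)$.
\end{theo}

\begin{proof}
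After twisting the $k$-structure of its source by an automorphism of $k$, the morphism $F$ becomes a finite $k$-morphism. This twist changes neither $G(X)$ nor its filtration. On each residue field $F$ induces the $p$-th power map, so $F$ has rank at most $0$, and Proposition \ref{key} applies. For the last assertion, note that $c(j,n)\geq 1$ if $pj>n$.
\end{proof}

\section{Denominators of the Chern character over an arbitrary field}

Let $k$ still be perfect of characteristic $p$. The direct image $F_*$ multiplies $r$-cycles by $p^r$. The transformation $\tau$ is unchanged by the twist just used, and it commutes with proper direct images. Hence the classical formula
\begin{equation}\label{eigen}
\tau_r(F_*x)=p^r\,\tau_r(x)\qquad (x\in G(X)).
\end{equation}

\begin{lem}\label{recursion}
Let $W$ be an integral quasi-projective scheme of dimension $n>r$ over a perfect field of characteristic $p$. There are classes $x_j\in G_j(W)$, for $r\le j<n$, such that
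$$\tau_r[\cO_W]=\sum_{j=r}^{n-1}p^{c(j,n)-r}\,\tau_r(x_j).$$
\end{lem}

\begin{proof}
By Theorem \ref{frob}, $F_*[\cO_W]=\sum_{j\le n}p^{c(j,n)}y_j$ with $y_j\in G_j(W)$. The left-hand side has generic rank $p^n$, and $c(n,n)=n$. Thus $y_n-[\cO_W]$ lies in $G_{n-1}(W)$. Since $c(n-1,n)\le n$, we may modify $y_{n-1}$ and assume that $y_n=[\cO_W]$. Applying $\tau_r$ and using \eqref{eigen}, we find
$$p^r(1-p^{n-r})\,\tau_r[\cO_W]=\sum_{j=r}^{n-1}p^{c(j,n)}\,\tau_r(y_j).$$
As $1-p^{n-r}$ is a unit of $\Z_{(p)}$, we may take $x_j=y_j/(1-p^{n-r})$.
\end{proof}

\begin{theo}\label{integrality}
Let $X$ be a separated scheme of finite type over any field $k$, and let $p$ be any prime number. For $0\le r\le n$,
$$p^{\lfloor (n-r)/(p-1)\rfloor}\,\tau_r(G_n(X))\subset A_r(X).$$
\end{theo}

\begin{proof}
By Theorem \ref{known}, we may assume that $k$ has characteristic $p$. It is enough to treat the class $[\cO_W]$, where $X=W$ is integral and quasi-projective of dimension $n$.

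Suppose first that $k$ is perfect. Fix $r$ and argue by induction on $n$. For $n=r$ we have $\tau_r[\cO_W]=[W]$. For $n>r$, use Lemma \ref{recursion}. By the induction hypothesis, the term of index $j$ lies in $p^{e_j}A_r(W)$, where
\begin{align*}
e_j&=c(j,n)-r-\Bigl\lfloor\frac{j-r}{p-1}\Bigr\rfloor\\
&\geq (j-r)-\Bigl\lfloor\frac{n-j}{p-1}\Bigr\rfloor-\Bigl\lfloor\frac{j-r}{p-1}\Bigr\rfloor
\geq-\Bigl\lfloor\frac{n-r}{p-1}\Bigr\rfloor .
\end{align*}
This settles the case of a perfect field.

Now let $k$ be arbitrary. Embed $W$ as a closed subscheme of an open subset $U$ of $\P^N_k$. By construction, $\tau[\cO_W]$ is the product of the Todd class of $T_U$ with the localized Chern character of a finite locally free resolution of $\cO_W$ on $U$. This description is compatible with extension of the ground field. We may thus assume that $k$ is finitely generated over $\F_p$.

Write $k=\F_p(B)$, where $B$ is a smooth integral affine $\F_p$-scheme, of dimension $m$, with trivial tangent bundle. Choose an open subset $\mathcal U\subset\P^N_B$ with generic fibre $U$. Let $\mathcal W$ be the closure of $W$ in $\mathcal U$. It is integral and quasi-projective over $\F_p$, of dimension $n+m$. The bundles $T_{\mathcal U/\F_p}$ and $T_{\mathcal U/B}$ have the same Todd class, and localized Chern characters commute with restriction to the generic fibre. The restriction map
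$$CH_{r+m}(\mathcal W)\otimes\Q\to CH_r(W)\otimes\Q$$
therefore sends $\tau_{r+m}[\cO_{\mathcal W}]$ to $\tau_r[\cO_W]$. It also sends $A_{r+m}(\mathcal W)$ into $A_r(W)$. Since $(n+m)-(r+m)=n-r$, the result for $\mathcal W$ over the perfect field $\F_p$ gives the result for $W$.
\end{proof}

Let $T_m=\prod_p p^{\lfloor m/(p-1)\rfloor}$ be the denominator of the $m$-th Todd polynomial. Letting $p$ vary in Theorem \ref{integrality}, we obtain:

\begin{cor}
Let $\mathcal F$ be a coherent sheaf on a separated scheme of finite type over a field, with support of dimension at most $n$. For $0\le r\le n$, the class $T_{n-r}\,\tau_r(\mathcal F)$ is the class of an $r$-cycle with integer coefficients. $\Box$
\end{cor}

\begin{rema}
Haution's construction of operations modulo torsion now applies in every degree. For $i\geq 1$ and $r=n-i(p-1)\geq 0$, the map $p^i\tau_r$ sends $G_n(X)$ into $A_r(X)$ and $G_{n-1}(X)$ into $pA_r(X)$. Composing with the natural map $CH_n(X)\to G_n(X)/G_{n-1}(X)$ gives a homomorphism $CH_n(X)\to A_r(X)/p$ which commutes with proper direct images.
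\end{rema}

\section{Cycles of small dimension over a perfect field}

From now on, $k$ is a perfect field of characteristic $p$.

\begin{theo}\label{small}
Let $X$ be a separated $k$-scheme of finite type, and let $a,r\geq 0$ be integers.

{\rm (i)} If $n<p^a(r+1)$, then $p^{ar}\,\tau_r(G_n(X))\subset A_r(X)$.

{\rm (ii)} If $n<p^{a+1}$, then $p^{a}\,\tau_1(G_n(X))\subset A_1(X)$.
\end{theo}

\begin{proof}
We may assume that $X$ is quasi-projective.

(i) For $m\geq 0$, put
$$H_m=\sum_{j\geq 0}p^{h(j,m)}\,G_j(X),\qquad h(j,m)=\max\Bigl(0,\Bigl\lceil\frac{j-m}{p-1}\Bigr\rceil\Bigr).$$
Let $m'=pm+p-1$. We claim that $F_*H_{m'}\subset H_m$. By Theorem \ref{frob}, it suffices to check that
$$h(i,m')+c(j,i)\geq h(j,m)\qquad\text{for } j\le i.$$
This is clear if $j\le m$. If $j>m$, the left-hand side is an integer which is at least
$$\frac{i-m'}{p-1}+\frac{pj-i}{p-1}=\frac{j-m}{p-1}+(j-m-1)\geq\frac{j-m}{p-1}.$$
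This proves the claim.

Since $m'+1=p(m+1)$, iterating the claim shows that $F_*^a$ maps $H_{p^a(r+1)-1}$ into $H_r$. The first of these modules contains $G_n(X)$. By Theorem \ref{integrality}, $\tau_r(H_r)\subset A_r(X)$. For $x\in G_n(X)$, formula \eqref{eigen} now gives $p^{ar}\tau_r(x)=\tau_r(F^a_*x)\in A_r(X)$.

(ii) We argue by induction on $n$, for all $a$ at once. The case $n\le 1$ is clear. For $n>1$, it suffices to show that each term $p^{c(j,n)-1}\tau_1(x_j)$ in Lemma \ref{recursion} lies in $p^{-a}A_1(W)$. If $pj>n$, then $c(j,n)\geq 1$, and $\tau_1(x_j)\in p^{-a}A_1(W)$ by induction. If $pj\le n$, then $a\geq 1$ and $j<p^a$, so that $\tau_1(x_j)\in p^{1-a}A_1(W)$ by induction.
\end{proof}

\begin{cor}
Let $X$ be an abelian variety of dimension $g\geq 1$ over $k$, and $\theta$ the class of a divisor on $X$. Then
$$p^{\lfloor\log_p g\rfloor}\,\frac{\theta^{g-1}}{(g-1)!}\in A_1(X).$$
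\end{cor}

\begin{proof}
The tangent bundle of $X$ is trivial, so $\tau_1[\cO_X(\theta)]=\theta^{g-1}/(g-1)!$. Apply Theorem \ref{small} (ii).
\end{proof}

\begin{rema}
For a principal polarization $\theta$, consider the least positive integer whose product with the minimal class $\theta^{g-1}/(g-1)!$ is the class of an integral cycle. In characteristic $p$, its $p$-part is thus at most $g$. The obvious bound, the $p$-part of $(g-1)!$, is exponential in $g$. For lower bounds over the complex numbers, see Engel and Schreieder \cite{ES}.
\end{rema}

\section{Degrees of the subvarieties of a hypersurface over a perfect field}

Let $X\subset \P^N_k$ be a closed subscheme. For $x\in G(X)$, let $P_x(m)=\chi(X,x\otimes\cO(m))$ be the Hilbert polynomial of $x$. By the Riemann--Roch theorem, its $r$-th derivative at $0$ is
\begin{equation}\label{hilbert}
P_x^{(r)}(0)=\deg\tau_r(x).
\end{equation}

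\begin{lem}\label{binomial}
Let $q=p^a$ with $a\geq 1$, and let $s\geq 1$. There is a polynomial $Q(t)=\sum Q_it^i\in\Z_{(p)}[t]$ such that
$$\binom{qt}{qs}=\pm\frac{Q(t)}{s!},\qquad Q_s\equiv 1 \bmod p,\qquad v(Q_{s+i})\geq i\quad (i\geq 1).$$
If $p=2$, then moreover $Q_{s+1}\equiv 2s \bmod 4$.
\end{lem}

\begin{proof}
In the numerator and the denominator of the binomial coefficient, separate the factors whose index is a multiple of $q$. This gives the formula, with $Q(t)=t(t-1)\cdots(t-s+1)\,U(t)$ and
$$U(t)=\prod_{0<l<qs,\ q\nmid l}\Bigl(1-\frac{q}{l}\,t\Bigr)=\sum_i U_it^i.$$
Each $q/l$ has positive valuation, so $v(U_i)\geq i$. As $U_0=1$, the assertions on $Q_s$ and $Q_{s+i}$ follow. If $p=2$, then $Q_{s+1}\equiv U_1=-\sum_l q/l \bmod 4$. Exactly $s$ terms of this sum have valuation $1$, namely those for which $l$ is an odd multiple of $q/2$. The other terms are divisible by $4$.
\end{proof}

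\begin{theo}\label{hyp}
Let $X\subset\P^N_k$ be any hypersurface of degree $d$ over a perfect field of characteristic $p$. Let $q=p^a>1$ divide $d$, and let $r\geq 0$. If $N\geq q(r+1)$, then $X$ contains an integral closed subscheme $Z$ of dimension $r$ such that
$$v(\deg Z)\le v(d/q).$$
In particular, if $p$ divides $d$ and $\dim X\geq 2p-1$, then $X$ contains a curve whose degree is not divisible by $d$.
\end{theo}

\begin{proof}
Choose a linear subspace of $\P^N_k$ of dimension $q(r+1)$. If it lies in $X$, we take for $Z$ a linear space. Otherwise we replace $X$ by its intersection with this subspace. We may thus assume that $N=q(r+1)$, so that $\dim X<q(r+1)$.

Let $x=[\cO_X(-N)]$. By Theorem \ref{small} (i) and \eqref{hilbert}, the number $\lambda=q^rP_x^{(r)}(0)$ is a $\Z_{(p)}$-linear combination of degrees of integral closed subschemes of $X$ of dimension $r$. Put $e=d/q$. It suffices to prove that $v(\lambda)=v(e)$.

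We have $P_x(m)=\binom{m}{N}-\binom{m-d}{N}$. With the notation of Lemma \ref{binomial} for $s=r+1$, this reads
$$P_x(qt)=\pm\frac{Q(t)-Q(t-e)}{(r+1)!}.$$
Taking the $r$-th derivative at $t=0$, we get
$$\lambda=\pm\sum_{i\geq 1}\gamma_i\,(-e)^i,\qquad \gamma_i=\frac{1}{i}\binom{r+i}{r+1}Q_{r+i}.$$
The coefficient $\gamma_1=Q_{r+1}$ is a unit. For $i\geq 2$ we have $v(\gamma_i)\geq i-1-v(i)$, which is positive unless $p=i=2$. In that case
$$2\gamma_2=(r+2)\,Q_{r+2}\equiv 2(r+1)(r+2)\equiv 0\bmod 4.$$
Thus $v(\gamma_i)>0$ for all $i\geq 2$, and $v(\lambda)=v(e)$. The last assertion of the theorem is the case $q=p$, $r=1$.
\end{proof}

\begin{rema}
The exponents in Theorem \ref{small} cannot be lowered. Let $q=p^a>1$ and $r\geq 1$. By \eqref{hilbert} and Lemma \ref{binomial} with $s=r$, the class $x=[\cO(-qr)]$ on $\P^{qr}_k$ satisfies $q^r\deg\tau_r(x)=\pm Q_r$, which is a unit. Hence (i) is optimal for $p^ar\le n<p^a(r+1)$, and (ii) is optimal for $p^a\le n<p^{a+1}$.
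\end{rema}

For several equations, the reduction of Theorem \ref{frob} modulo $p$ already gives a result.

\begin{theo}
Let $X\subset\P^N_k$ be defined by forms of positive degrees $d_1,\dots,d_c$ over a perfect field of characteristic $p$. Let $q_i$ be the largest power of $p$ dividing $d_i$, and let $q=p^a$ satisfy $q>\sum_i(q_i-1)$. If $r\geq 0$ and
$$N\geq qr+q_1+\dots+q_c,$$
then $X$ contains an integral closed subscheme of dimension $r$ and of degree prime to $p$.
\end{theo}

\begin{proof}
After restricting the forms to a linear subspace, we may assume that $N=qr+\sum q_i$. Let $S$ be the operator $P(m)\mapsto P(m-1)$ on polynomials.

Let $Y\subset \P^N_k$ be a closed subscheme and $f$ a form of degree $d$. To a coherent sheaf $\mathcal F$ on $Y$, associate the class of the cokernel of $f:\mathcal F(-d)\to\mathcal F$ minus the class of its kernel. This defines a homomorphism $G(Y)\to G(Y\cap\{f=0\})$, which acts on Hilbert polynomials by $1-S^d$. It maps $G_j$ into $G_{j-1}$, as one checks on the structure sheaves of integral subschemes, whether or not $f$ vanishes on them. Starting from $[\cO(-N)]$ and applying this $c$ times, we obtain a class $x\in G_{N-c}(X)$ with
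$$P_x=\prod_{i=1}^c(1-S^{d_i})\binom{m}{N}.$$

In $\F_p[S]$ we have $(1-S^q)^r\prod_i(1-S^{d_i})=(1-S)^NR(S)$, with $R(1)\neq0$. Since $(1-S)^N\binom{m}{N}=1$, the values of $(1-S^q)^rP_x$ at the integers are prime to $p$. By the projection formula, $F^a_*x$ has Hilbert polynomial $P_x(qm)$. The values of $(1-S)^rP_{F_*^ax}$ at the integers are therefore prime to $p$.

On the other hand, $N-c=qr+\sum(q_i-1)<q(r+1)$. Applying Theorem \ref{frob} $a$ times, we may write $F_*^ax=y+pz$, with $y\in G_r(X)$ and $z\in G(X)$. The polynomial $P_z$ takes values in $\Z_{(p)}$ at the integers, so the constant $(1-S)^rP_y$ is a unit. This constant is a $\Z_{(p)}$-linear combination of degrees of integral closed subschemes of $X$ of dimension $r$. One of these degrees is thus prime to $p$.
\end{proof}

\end{document}
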